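\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problemW}{Problem $\mathbf{(W)}$}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Optimal wells for many eigenvalues]{Optimal potential wells for many eigenvalues and the Lieb--Thirring conjecture for square wells in high dimensions}
\author{Claude}
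\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a bounded open set $\Omega\subset\R^d$, $d\ge2$, we look for a subset $E$ of prescribed volume which minimizes the sum of the first $N$ Dirichlet eigenvalues of $-\Delta+\alpha\one_{\Omega\setminus E}$. For $N=1$ this is the composite membrane problem, and for large $N$ it is the ground state problem of the continuum Falicov--Kimball model.

We show that the Berezin--Li--Yau inequality keeps its sharp constant when the hard wall is replaced by a barrier of explicit finite height. For $d\ge17$ the barrier need only reach the Fermi energy. This proves the Lieb--Thirring conjecture on the sum of eigenvalues for square wells of arbitrary shape in these dimensions. Above the same height we prove that the minimal sum has a two-term expansion and that optimal sets converge to a ball as $N\to\infty$, provided that the ball fits in $\Omega$.

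The method also gives phase segregation in the lattice Falicov--Kimball model at every positive coupling, when the electron density is low.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the best shape of a potential well which has to hold many fermions. Let $\Omega\subset\R^d$, $d\ge2$, be a bounded open set. For a measurable set $E\subset\Omega$ and $\alpha>0$, let $\lambda_1(\alpha,E)\le\lambda_2(\alpha,E)\le\cdots$ be the eigenvalues of
\begin{equation*}
-\Delta u+\alpha\one_{\Omega\setminus E}\,u=\lambda u,\qquad u\in H^1_0(\Omega).
\end{equation*}
For $0<V<|\Omega|$ and $N\ge1$, put
\begin{equation}\label{eq-Lambda}
\Lambda_N(\alpha,V)=\inf_{|E|=V}\ \sum_{k=1}^N\lambda_k(\alpha,E).
\end{equation}
A set which attains the infimum is called an optimal well. With $\omega_d$ the volume of the unit ball, set
\begin{equation*}
\rho_d=\frac{\omega_d}{(2\pi)^d},\qquad L_d=\frac{2\rho_d}{d+2},\qquad \mu_N=\Big(\frac N{\rho_dV}\Big)^{2/d}.
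\end{equation*}
If $\alpha$ exceeds the Fermi energy $\mu_N$, Weyl's law predicts the value $\frac d{d+2}N\mu_N$ for the sum in \eqref{eq-Lambda}, whatever the shape of $E$. However, an optimal well depends on $N$, and it might do better by developing a structure on the scale of the wavelength.

\begin{problemW}
For $\alpha$ proportional to $\mu_N$, determine:
\begin{enumerate}[(i)]
\item whether the semiclassical value is a lower bound for all wells,
\item the next term in $\Lambda_N(\alpha,V)$ as $N\to\infty$,
\item the limit shape of optimal wells.
\end{enumerate}
\end{problemW}

\subsection{History}
For $N=1$, \eqref{eq-Lambda} is the composite membrane problem of Chanillo, Grieser, Imai, Kurata and Ohnishi \cite{CGI}. For $\alpha=\infty$, that is, for the Dirichlet Laplacian on $E$, part (i) is the inequality of Berezin \cite{Be} and Li and Yau \cite{LY}, to which Melas \cite{Me} added a remainder term. Parts (ii) and (iii) with hard walls were studied by Freitas \cite{Fr}. For Riesz means over convex domains, convergence to a ball was proved by Larson \cite{La} and by Frank and Larson \cite{FL}.

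With $\alpha$ finite, the problem has mostly been considered on the lattice, where it is the model of Falicov and Kimball \cite{FK}; see the survey \cite{GU}. The segregation principle of Freericks and Falicov \cite{FF} predicts that at strong coupling an optimal well has a small boundary. Freericks, Lieb and Ueltschi \cite{FLU} proved it by bounding the energy from below by a bulk term plus a boundary term; see also \cite{Go}. They treat a finite barrier as a perturbation of an infinite one, and the height which they require diverges as the density tends to zero.

When $\alpha$ equals the Fermi energy, part (i) is a case of the conjecture of Lieb and Thirring \cite{LT} that, for $d\ge3$ and all potentials $W\ge0$,
\begin{equation}\label{eq-LT}
\tr(-\Delta-W)_-\le L_d\int_{\R^d}W^{1+d/2}\dd x .
\end{equation}
Laptev and Weidl \cite{LW} proved the corresponding statement for moments of order at least $3/2$, and \eqref{eq-LT} holds with the constant $1.456\,L_d$ by \cite{FHJN}. We refer to \cite{FLW} for an account of the subject. To our knowledge, \eqref{eq-LT} has not been proved in any dimension for the class of square wells $W=\mu\one_E$.

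\subsection{Main results}
Our threshold for the ratio of the barrier to the Fermi energy is
\begin{equation}\label{eq-Ud}
U_d=\begin{cases}1+\dfrac{12}{d-1}&\text{if }2\le d\le16,\\[2mm] 1&\text{if }d\ge17.\end{cases}
\end{equation}
The first result answers part (i) of Problem (W) above this threshold. The operator in it acts on $L^2(\R^d)$.

\begin{theorem}\label{thm-soft}
Let $d\ge2$, $\mu>0$ and $\alpha\ge U_d\,\mu$. Then every set $E\subset\R^d$ of finite measure satisfies
\begin{equation}\label{eq-soft}
\tr\big(-\Delta+\alpha\one_{\R^d\setminus E}-\mu\big)_-\le L_d\,\mu^{1+d/2}|E|.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor-LT}
For $d\ge17$ the Lieb--Thirring conjecture \eqref{eq-LT} holds for all square wells. More generally, for $s\ge1$, $\mu>0$ and $|E|<\infty$,
\begin{equation*}
\tr(-\Delta-\mu\one_E)_-^s\le\frac{|E|}{(2\pi)^d}\int_{\R^d}(\mu-|\xi|^2)_+^s\dd\xi .
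\end{equation*}
\end{corollary}

The constants are sharp by Weyl's law. Some restriction on the dimension is needed in the corollary. Indeed, for $d=1$, $\mu=1$ and $E=(-1,1)$, the lowest eigenvalue is $k^2-1=-0.453\ldots$, where $k=\cos k$, while $L_1|E|=0.424\ldots$. We do not claim that the numbers in \eqref{eq-Ud} are optimal. We do not prove \eqref{eq-LT} for general potentials, nor for square wells when $3\le d\le16$.

The proofs of Berezin and of Li and Yau rely on the eigenfunctions being supported in $E$. With a finite barrier they leak out, and this lowers the energy. We keep the two nonnegative terms which the classical argument discards, namely the energy of particles above the Fermi level and that of holes below it. This splitting is standard for the Fermi gas; see \cite{FLLS}. We bound the sum of these terms from below, and the effect of the leakage from above, by two translation invariant quadratic forms in $\one_E$. It then suffices to compare two explicit Fourier multipliers, and the geometry of $E$ plays no role.

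Our second result answers parts (ii) and (iii). Let $B_*$ denote a ball of volume $V$.

\begin{theorem}\label{thm-ball}
Let $d\ge2$ and $U>U_d$, and assume that $\Omega$ contains a closed ball of volume $V$. Then:
\begin{enumerate}[(i)]
\item For each $N$ there is an optimal well for $\alpha=U\mu_N$.
\item There is $\sigma\in(0,\infty)$, depending only on $d$ and $U$, such that
\begin{equation*}
\Lambda_N(U\mu_N,V)=\frac d{d+2}N\mu_N+\big(\sigma\Per(B_*)+o(1)\big)\mu_N^{(d+1)/2}\quad\text{as }N\to\infty .
\end{equation*}
\item For any choice of optimal wells $E_N$ there are $x_N\in\R^d$ with $|E_N\triangle(x_N+B_*)|\to0$.
\end{enumerate}
\end{theorem}

No regularity or convexity is imposed on the competitors. For $d\ge17$ the theorem covers every $U>1$. The proof follows the usual pattern for sharp interface limits, with a cell formula for the surface tension $\sigma$ and a blowup on the reduced boundary; compare \cite{AB}. Our energy density has no sign, so we need a localized form of Theorem \ref{thm-soft}.

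The last result concerns the lattice. Let $-\Delta$ be the operator on $\ell^2(\Z^d)$ with symbol $\varepsilon(\xi)=\sum_i(2-2\cos\xi_i)$, $\xi\in[-\pi,\pi]^d$. For a finite set $E\subset\Z^d$, let $\Sigma_N(U,E)$ be the sum of the first $N$ min-max values of $-\Delta+U\one_{\Z^d\setminus E}$, and let $|\partial E|$ be the number of edges leaving $E$. A density $0<\nu\le1$ determines a Fermi energy $\mu\in(0,4d]$ and an energy per site $e(\nu)$ through
\begin{equation}\label{eq-bulk}
\nu=(2\pi)^{-d}|\{\varepsilon<\mu\}|,\qquad e(\nu)=(2\pi)^{-d}\int_{\{\varepsilon<\mu\}}\varepsilon\dd\xi .
\end{equation}

\begin{theorem}\label{thm-lattice}
There is $c>0$, depending only on $d$, with the following property. If $U>0$ and $\nu=N/|E|\le c\min\{U,1\}^{d/2}$, then
\begin{equation*}
c\,\nu^{1+2/d}|\partial E|\le\Sigma_N(U,E)-e(\nu)|E|\le\nu\,|\partial E| .
\end{equation*}
In particular, a set which minimizes $\Sigma_N(U,\cdot)$ among sets of its cardinality has $|\partial E|\le C\nu^{-2/d}|E|^{1-1/d}$, with $C$ depending only on $d$.
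\end{theorem}

Thus a bound of the type proved in \cite{FLU} for strong coupling holds at every positive coupling if the density is low. For small $U$ the order $U^{d/2}$ is optimal, because $\Sigma_N(U,E)\le NU$ while $e(\nu)/\nu$ is comparable to $\nu^{2/d}$.

\subsection{Outline}
Section \ref{sec-pre} fixes the notation, and Section \ref{sec-phy} restates Problem (W) in terms of an excess energy. Existence and a family of trial states are treated in Section \ref{sec-basic}. We compare the two multipliers in Section \ref{sec-mult} and prove Theorem \ref{thm-soft} and Corollary \ref{cor-LT} in Section \ref{sec-soft}. The surface tension is constructed in Section \ref{sec-tension}, and Theorem \ref{thm-ball} is proved in Section \ref{sec-shape}. Section \ref{sec-lattice} contains the proof of Theorem \ref{thm-lattice}.

\section{Preliminaries}\label{sec-pre}

\subsection{Notations}
Except in Section \ref{sec-lattice}, we fix $U>U_d$ and use the following conventions.
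\begin{enumerate}
\item The constants $c,C>0$ depend only on $d$ and $U$.
\item $B_r$ is the ball of radius $r$ about the origin, $Q_r=(-r/2,r/2)^d$ and $\HH=\{x_d<0\}$.
\item The Fourier transform $f\mapsto\hat f$ is unitary. For operators, $\|\cdot\|_2$ is the Hilbert--Schmidt norm.
\item $H_E=-\Delta+U\one_{\R^d\setminus E}$.
\item $T_+$ and $T_-$ are the Fourier multipliers with symbols $(|\xi|^2-1)_+$ and $(1-|\xi|^2)_+$. Thus $-\Delta-1=T_+-T_-$ and $(2\pi)^{-d}\int T_-\dd\xi=L_d$.
\item A cutoff is a Lipschitz function $\chi:\R^d\to[0,1]$.
\item The nonlocal perimeter of $E$ and its density are
\begin{equation*}
\cP(E)=\int_{\R^d}p_E\dd x,\qquad p_E(x)=\int_{B_1}|\one_E(x+h)-\one_E(x)|\dd h .
\end{equation*}
\item We fix a probability density $j\in C_c^\infty(B_1)$ and put $\psi_E=j*\one_E$. Then
\begin{equation}\label{eq-psi}
|\psi_E-\one_E|+|\nabla\psi_E|\le Cp_E\le C .
\end{equation}
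\end{enumerate}

\subsection{States}
A state is an operator $\gamma=\sum_kn_k\langle u_k,\cdot\rangle u_k$, where the $u_k$ are orthonormal in $L^2(\R^d)$, $0<n_k\le1$ and $\sum_kn_k\|u_k\|_{H^1}^2<\infty$. It is a state in an open set $O$ if all $u_k$ belong to $H^1_0(O)$. Traces such as $\tr(H_E\gamma)$ are understood in the sense of quadratic forms. We use two forms of the min-max principle. First,
\begin{equation}\label{eq-minmax}
-\tr(H_E-1)_-=\inf_\gamma\tr\big((H_E-1)\gamma\big).
\end{equation}
Second, the sum of the first $N$ Dirichlet eigenvalues of $H_E$ in a bounded open set $O$ is the minimum of $\tr(H_E\gamma)$ over states in $O$ of trace $N$.

\subsection{A nonlocal seminorm}
With the convention $0/0=0$, define
\begin{equation}\label{eq-b}
b(\eta)=\frac1{(2\pi)^d}\int\frac{T_+(\xi+\eta)\,T_-(\xi)}{T_+(\xi+\eta)+T_-(\xi)}\dd\xi,\qquad [f]^2=\int|\hat f(\eta)|^2b(\eta)\dd\eta .
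\end{equation}
We shall often use the variables
\begin{equation}\label{eq-udelta}
u=T_-(\xi),\qquad\delta=|\xi+\eta|^2-|\xi|^2 .
\end{equation}
The integrand defining $b$ equals $u(1-u/\delta)_+$ if $\delta>0$ and vanishes otherwise.

\begin{lemma}\label{lem-semi}
If $|E|<\infty$ and $\phi$ is a cutoff, then
\begin{equation*}
[\one_E]^2\ge c\,\cP(E),\qquad[\phi\one_E]^2\le C\int\phi^2p_E\dd x+C\Lip(\phi)^2|E| .
\end{equation*}
If moreover $|E|\ge1$, then $\cP(E)\ge c|E|^{1-1/d}$.
\end{lemma}

\begin{proof}
The function $b$ is continuous, positive for $\eta\ne0$, and tends to $L_d$ at infinity. Let $0<|\eta|\le1$. The integrand defining $b$ is at most $3|\eta|$ and is supported in the shell $\{0<u<3|\eta|\}$. On the set where $\xi\cdot\eta>|\eta|/2$ and $|\eta|/4<u<|\eta|/2$, which has measure at least $c|\eta|$, we have $\delta\ge|\eta|$ and the integrand is at least $|\eta|/8$. Hence $b(\eta)$ is comparable to $\min\{|\eta|^2,1\}$ on $\R^d$. So is $\int_{B_1}|e^{ih\cdot\eta}-1|^2\dd h$, and therefore $[f]^2$ is comparable to
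\begin{equation*}
\int_{B_1}\int_{\R^d}|f(x+h)-f(x)|^2\dd x\dd h .
\end{equation*}
This gives the first inequality. The second follows because the increment of $\phi\one_E$ is
\begin{equation*}
\phi(x)\big(\one_E(x+h)-\one_E(x)\big)+\one_E(x+h)\big(\phi(x+h)-\phi(x)\big).
\end{equation*}
Finally, for a positive integer $k$ the triangle inequality yields
\begin{equation*}
k^{d+1}\cP(E)\ge\int_{B_k}|E\triangle(E-h)|\dd h\ge2|E|\big(\omega_dk^d-|E|\big).
\end{equation*}
Take the least $k$ with $\omega_dk^d\ge2|E|$.
\end{proof}

\section{Physical interpretation}\label{sec-phy}

Think of $\Omega\setminus E$ as filled with heavy particles which repel $N$ free spinless electrons. The sum in \eqref{eq-Lambda} is the ground state energy of the electrons, and the heavy particles arrange themselves so as to minimize it. In units where the Fermi energy is one, the excess of energy over that of a homogeneous gas is
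\begin{equation*}
\cE(E,\gamma)=\tr\big((H_E-1)\gamma\big)+L_d|E| .
\end{equation*}
The part of it seen by a cutoff $\chi$ is
\begin{equation*}
\cE(E,\gamma;\chi)=\tr\big((H_E-1)\chi\gamma\chi\big)+L_d\int_E\chi^2\dd x,
\end{equation*}
which depends on $E$ only through $E\cap\{\chi>0\}$.

From now on we write $R=\mu_N^{1/2}$. If $|E|=V$, then $\rho_d|RE|=N$ and $N-L_d|RE|=\frac d{d+2}N$. Dilating by $R$, we obtain
\begin{equation}\label{eq-scale}
\Lambda_N(U\mu_N,V)=\mu_N\Big(\frac d{d+2}N+m_N\Big),\qquad m_N=\inf\cE(RE,\gamma),
\end{equation}
where $E$ runs over the subsets of $\Omega$ of volume $V$ and $\gamma$ over the states in $R\Omega$ of trace $N$. Thus Theorem \ref{thm-ball}(ii) says that $m_N$ is a surface energy of order $R^{d-1}$.

\section{Basic properties}\label{sec-basic}

Existence follows from the bathtub principle, as it does for $N=1$ in \cite{CGI}.

\begin{lemma}\label{lem-exist}
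The infimum in \eqref{eq-Lambda} is attained.
\end{lemma}

\begin{proof}
Take a minimizing sequence $E_l$, with first $N$ orthonormal eigenfunctions $u_k^l$. Along a subsequence, $u^l_k\to u_k$ weakly in $H^1_0(\Omega)$ and strongly in $L^2(\Omega)$, so the $u_k$ are orthonormal. Put $\varrho=\sum_k|u_k|^2$, and choose $t$ and $E\subset\Omega$ with $|E|=V$ and $\{\varrho>t\}\subset E\subset\{\varrho\ge t\}$. Then $\int_{\Omega\setminus E}\varrho\le\int_{\Omega\setminus E_l}\varrho$ for every $l$. Hence
\begin{equation*}
\sum_{k=1}^N\lambda_k(\alpha,E)\le\sum_{k=1}^N\int|\nabla u_k|^2+\alpha\int_{\Omega\setminus E}\varrho\le\Lambda_N(\alpha,V).\qedhere
\end{equation*}
\end{proof}

Let $\Pi_k$ be the Fourier multiplier with symbol $\one_{\{|\xi|<k\}}$.

\begin{lemma}[Trial states]\label{lem-trial}
There is $C_0=C_0(d,U)$ with the following property. Let $|E|<\infty$ and $\frac12\le k\le2$, let $\chi$ be a cutoff, and put $\phi=\chi\psi_E$. Then $\phi\Pi_k\phi$ is a state of trace $\rho_dk^d\int\phi^2$, and
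\begin{equation*}
\tr\big((H_E-1)\phi\Pi_k\phi\big)+L_d\int_E\chi^2\le C_0\int\big(\chi^2p_E+|\nabla\chi|^2\big)+C_0(k-1)^2|E| .
\end{equation*}
\end{lemma}

\begin{proof}
Writing $\Pi_k$ as a superposition of plane waves gives the trace, and also
\begin{equation*}
\tr\big((H_E-1)\phi\Pi_k\phi\big)=\rho_d\Big(\frac{d\,k^{d+2}}{d+2}-k^d\Big)\int\phi^2+\rho_dk^d\int\big(|\nabla\phi|^2+U\one_{\R^d\setminus E}\,\phi^2\big).
\end{equation*}
The coefficient of $\int\phi^2$ is at most $-L_d+C(k-1)^2$, and $\int\phi^2\le|E|$. By \eqref{eq-psi},
\begin{equation*}
|\chi^2\one_E-\phi^2|\le C\chi^2p_E,\qquad|\nabla\phi|^2\le C\chi^2p_E+2|\nabla\chi|^2 .
\end{equation*}
The first of these bounds also controls $\one_{\R^d\setminus E}\,\phi^2$, and the lemma follows.
\end{proof}

\section{Comparison of two multipliers}\label{sec-mult}

We now introduce the multiplier which controls the leakage. Set
\begin{align*}
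\kappa&=\frac1{U-1},&\theta&=\frac{12}{(d-1)(U-1)}&&\text{if }2\le d\le16,\\
\kappa&=\frac1U,&\theta&=\frac{12(d+1)}{(d-1)(d-3)}&&\text{if }d\ge17 .
\end{align*}
In the first case $\theta<1$ because $U>U_d$, and in the second $\theta\le27/28$. Let
\begin{equation}\label{eq-a}
\begin{split}
Z(\xi)&=\Big(\frac1{U-T_-(\xi)}-\kappa\Big)_+,\\
a(\eta)&=\frac1{(2\pi)^d}\int\big(T_-(\xi+\eta)-T_-(\xi)\big)^2\Big(\frac\kappa2+Z(\xi)\Big)\dd\xi .
\end{split}
\end{equation}
The comparison of $a$ with $b$ reduces to two inequalities in one variable.

\begin{lemma}\label{lem-1d}
For $\beta>-1$ and $t>0$, let $J=\int_0^1v(1-v/t)_+(1-v)^\beta\dd v$. Then
\begin{equation}\label{eq-1d-1}
\int_0^1\min\{v,t\}^2(1-v)^\beta\dd v\le\frac6{\beta+1}J .
\end{equation}
If $\beta\ge2$, then also
\begin{equation}\label{eq-1d-2}
\int_0^1\min\{v,t\}^2\Big(\frac2{1-v}-1\Big)(1-v)^\beta\dd v\le\frac{6(\beta+2)}{\beta(\beta+1)}J .
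\end{equation}
\end{lemma}

\begin{proof}
Integration by parts gives, for $q>0$,
\begin{equation}\label{eq-parts}
\int_0^1\min\{v,t\}^2(1-v)^{q-1}\dd v=\frac2q\int_0^tv(1-v)_+^q\dd v .
\end{equation}
For a nonincreasing function $g$, Chebyshev's integral inequality for the measure $v^k\dd v$ on $(0,t)$ reads
\begin{equation}\label{eq-cheb}
\int_0^tv^k(1-v/t)g\dd v\ge\frac1{k+2}\int_0^tv^kg\dd v .
\end{equation}
To obtain \eqref{eq-1d-1}, use these with $q=\beta+1$, $k=1$ and $g=(1-v)_+^{\beta+1}$, and note that $g\le(1-v)^\beta$ on $(0,1)$.

Now let $\beta\ge2$, $g=(1-v)_+^\beta$ and $M_k=\int_0^tv^kg\dd v$. By \eqref{eq-parts}, the left side of \eqref{eq-1d-2} equals
\begin{equation*}
\frac4\beta M_1-\frac2{\beta+1}(M_1-M_2)=\frac{2(\beta+2)}{\beta(\beta+1)}\Big(M_1+\frac\beta{\beta+2}M_2\Big).
\end{equation*}
On the other hand, using $-g'\ge\beta g$ and \eqref{eq-cheb} with $k=2$,
\begin{align*}
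3J-M_1&=\int_0^t\big(v^2(1-v/t)\big)'g\dd v=\int_0^tv^2(1-v/t)(-g')\dd v\\
&\ge\frac\beta4M_2\ge\frac\beta{\beta+2}M_2 .
\end{align*}
The last two displays give \eqref{eq-1d-2}.
\end{proof}

\begin{lemma}\label{lem-ab}
We have $a(\eta)\le\theta\,b(\eta)$ for all $\eta\in\R^d$.
\end{lemma}

\begin{proof}
Fix $\eta\ne0$ and use the variables \eqref{eq-udelta}. The map $\xi\mapsto-\xi-\eta$ exchanges $|\xi|$ and $|\xi+\eta|$, so we can fold the integral in \eqref{eq-a} onto the half-space $\{\delta>0\}$. There $T_-(\xi)-T_-(\xi+\eta)=\min\{u,\delta\}$ and $Z(\xi+\eta)\le Z(\xi)$. Hence
\begin{align*}
(2\pi)^da(\eta)&\le\int_{\{\delta>0,\ |\xi|<1\}}\min\{u,\delta\}^2(\kappa+2Z)\dd\xi,\\
(2\pi)^db(\eta)&=\int_{\{\delta>0,\ |\xi|<1\}}u(1-u/\delta)_+\dd\xi .
\end{align*}
We compare the integrals on each hyperplane $\{\xi\cdot\eta=s|\eta|\}$, on which $\delta$ is constant. Put $m=1-s^2\in(0,1]$ and let $\zeta$ be the component of $\xi$ orthogonal to $\eta$, so that $u=m-|\zeta|^2$. Write $u=mv$, $\delta=mt$ and $\beta=(d-3)/2$. In polar coordinates $\dd\zeta$ becomes a constant multiple of $(1-v)^\beta\dd v$. It is therefore enough to show that
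\begin{equation}\label{eq-slice}
m\int_0^1\min\{v,t\}^2(\kappa+2Z)(1-v)^\beta\dd v\le\theta J .
\end{equation}
If $d\le16$, then $Z=0$, and \eqref{eq-slice} follows from \eqref{eq-1d-1} since $6\kappa/(\beta+1)=\theta$. If $d\ge17$, then
\begin{equation*}
\kappa+2Z=\frac1U\Big(\frac2{1-mv/U}-1\Big)\le\frac2{1-v}-1,
\end{equation*}
and \eqref{eq-slice} follows from \eqref{eq-1d-2}, whose constant equals $\theta$.
\end{proof}

\section{The semiclassical inequality}\label{sec-soft}

Throughout this section $E$ has finite measure, $\gamma$ is a state and $\chi$ is a cutoff. We first remove $\gamma$ from the problem.

\begin{lemma}\label{lem-key}
Let $w=\chi\one_E$ and $K=T_-w-wT_-$. Then
\begin{equation*}
\cE(E,\gamma;\chi)\ge[\chi w]^2-\big\|(U-T_-)^{-1/2}K\one_E\big\|_2^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Put $z=\chi-w$, so that $zw=0$. Since $\tr(wT_-w)=L_d\int_E\chi^2$, expanding $\chi\gamma\chi$ in the term with $T_-$ gives
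\begin{align*}
\cE(E,\gamma;\chi)&=\tr(T_+\chi\gamma\chi)+\tr\big((1-\gamma)wT_-w\big)\\
&\quad+\tr\big((U-T_-)z\gamma z\big)-2\operatorname{Re}\tr(\gamma zT_-w)\\
&=:I_1+I_2+I_3-I_4 .
\end{align*}

We begin with $I_1+I_2$. Split the operator of multiplication by $\chi w$ as $X+Y$, where $X=\chi\gamma w$ and $Y=\chi(1-\gamma)w$. From $\gamma w^2\gamma\le\gamma$ and $(1-\gamma)\chi^2(1-\gamma)\le1-\gamma$ we get
\begin{equation*}
\|T_+^{1/2}X\|_2^2\le I_1,\qquad\|YT_-^{1/2}\|_2^2\le I_2 .
\end{equation*}
The operator $X$ is Hilbert--Schmidt and $\chi w\in L^1\cap L^\infty$. So $X$ and $Y$ have kernels in Fourier space, and
\begin{equation*}
X(\xi,\xi')+Y(\xi,\xi')=(2\pi)^{-d/2}\widehat{\chi w}(\xi-\xi').
\end{equation*}
By the Cauchy--Schwarz inequality, pointwise in $(\xi,\xi')$,
\begin{equation*}
T_+(\xi)|X|^2+T_-(\xi')|Y|^2\ge\frac{T_+(\xi)\,T_-(\xi')}{T_+(\xi)+T_-(\xi')}\,|X+Y|^2 .
\end{equation*}
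Integrating, we find $I_1+I_2\ge[\chi w]^2$.

Next, $zT_-w=zK\one_E$, because $zw=0$ and $w\one_E=w$. Since $\gamma^2\le\gamma$, we also have $\|\gamma z(U-T_-)^{1/2}\|_2^2\le I_3$. Therefore
\begin{align*}
|I_4|&\le2\big\|\gamma z(U-T_-)^{1/2}\big\|_2\,\big\|(U-T_-)^{-1/2}K\one_E\big\|_2\\
&\le I_3+\big\|(U-T_-)^{-1/2}K\one_E\big\|_2^2 .\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem-coercive}
The following estimates hold:
\begin{align}
\cE(E,\gamma)&\ge c\,\cP(E),\label{eq-coercive}\\
\cE(E,\gamma;\chi)&\ge-C\int_{\{0<\chi<1\}}p_E\dd x-C\Lip(\chi)^2|E| .\label{eq-local}
\end{align}
\end{lemma}

\begin{proof}
We keep the notation of Lemma \ref{lem-key}. Since $(U-T_-)^{-1}\le\kappa+Z$,
\begin{equation*}
\big\|(U-T_-)^{-1/2}K\one_E\big\|_2^2\le\kappa\|K\one_E\|_2^2+\|Z^{1/2}K\|_2^2 .
\end{equation*}
In physical space $K(x,y)=g(x-y)(w(y)-w(x))$, where $g$ is the convolution kernel of $T_-$. The function $g$ is even, and $\int|x|^2g^2\dd x<\infty$ because the symbol of $T_-$ lies in $H^1(\R^d)$. Thus $|K(x,y)|$ is symmetric, and it vanishes when both points are outside $E$. It follows that
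\begin{equation*}
\|K\one_E\|_2^2=\frac12\|K\|_2^2+\frac12\iint_{E\times E}|K(x,y)|^2\dd x\dd y\le\frac12\|K\|_2^2+C\Lip(\chi)^2|E| .
\end{equation*}
In Fourier space $K$ has the kernel $(2\pi)^{-d/2}(T_-(\xi)-T_-(\xi'))\hat w(\xi-\xi')$. By Lemma \ref{lem-ab},
\begin{equation*}
\frac\kappa2\|K\|_2^2+\|Z^{1/2}K\|_2^2=\int|\hat w|^2a\dd\eta\le\theta[w]^2 .
\end{equation*}
Lemma \ref{lem-key} now yields
\begin{equation*}
\cE(E,\gamma;\chi)\ge[\chi w]^2-\theta[w]^2-C\Lip(\chi)^2|E| .
\end{equation*}
For $\chi=1$ the right side is $(1-\theta)[\one_E]^2$, and \eqref{eq-coercive} follows from Lemma \ref{lem-semi}. In general, the triangle inequality gives
\begin{equation*}
\theta[w]^2\le\theta\big([\chi w]+[(1-\chi)w]\big)^2\le[\chi w]^2+\frac\theta{1-\theta}[(1-\chi)w]^2 .
\end{equation*}
Lemma \ref{lem-semi} with $\phi=\chi(1-\chi)$ then proves \eqref{eq-local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-soft}]
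After a dilation we may assume $\mu=1$ and $\alpha=U$. If $U>U_d$, then $\cE(E,\gamma)\ge0$ for all states by \eqref{eq-coercive}. Letting $U\downarrow U_d$ with $\gamma$ fixed gives the same for $U=U_d$. In view of \eqref{eq-minmax}, this is \eqref{eq-soft}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-LT}]
For $s=1$, take $\alpha=\mu$ in Theorem \ref{thm-soft}. For $s>1$ we use the argument of Aizenman and Lieb \cite{AL}. If $t>0$, then $-\Delta-\mu\one_E+t\ge-\Delta-(\mu-t)_+\one_E$, so
\begin{equation*}
\tr(-\Delta-\mu\one_E+t)_-\le\frac{|E|}{(2\pi)^d}\int(|\xi|^2-\mu+t)_-\dd\xi .
\end{equation*}
Now integrate in $t$, using $x_-^s=s(s-1)\int_0^\infty t^{s-2}(x+t)_-\dd t$.
\end{proof}

\section{Surface tension}\label{sec-tension}

The best interface between the well and the barrier need not be flat on the unit scale. We therefore define the surface tension by minimizing over all local modifications of a half-space.

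\begin{definition}\label{def-cell}
A cell consists of a number $r>2$, a measurable set $G$ which agrees with $\HH$ outside $Q_{r-2}$, a state $\gamma$, and cutoffs $\chi,\tilde\chi$ such that $\chi^2+\tilde\chi^2=1$ and $\chi=0$ outside $Q_{r-2}$. Its cost is
\begin{equation*}
\frac1{r^{d-1}}\Big(\cE(G,\gamma;\chi)+C_0\int_{Q_r}\big(\tilde\chi^2p_G+|\nabla\tilde\chi|^2\big)\dd x\Big),
\end{equation*}
with $C_0$ from Lemma \ref{lem-trial}. The surface tension $\sigma=\sigma(d,U)$ is the infimum of the costs of all cells.
\end{definition}

\begin{lemma}[Upper bound]\label{lem-upper}
Under the hypotheses of Theorem \ref{thm-ball} we have $0<\sigma<\infty$ and
\begin{equation*}
\limsup_{N\to\infty}R^{1-d}m_N\le\sigma\Per(B_*).
\end{equation*}
\end{lemma}

\begin{proof}
Fix a cell, with cost $\sigma'$. We pave a large sphere with copies of it. The error terms below may depend on the cell and on $V$. We may assume that $B_*=B_{r_*}$ has its closure in $\Omega$. Put $s=Rr_*-r\sqrt d$.

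There are rigid motions $S_1,\dots,S_n$ such that $S_i0\in\partial B_s$, the half-space $S_i\HH$ contains $B_s$, the cubes $S_iQ_r$ are disjoint, and
\begin{equation}\label{eq-pack}
nr^{d-1}=\big(\Per(B_*)+o(1)\big)R^{d-1}.
\end{equation}
To see this, fix $\tau>0$ and cover all but a fraction $\tau$ of the unit sphere by finitely many disjoint closed caps of small radius. On each cap, dilated by $s$, place the centers above a square grid of spacing $(1+\tau)r$ in the tangent plane at the pole, with the cubes nearly parallel to the grid. If the caps are small enough, these cubes have disjoint projections on that plane. Cubes on different caps are disjoint for large $R$. Letting $\tau$ and the radii tend to zero slowly gives \eqref{eq-pack}.

Let $E'$ agree with $S_iG$ on each $S_iQ_{r-2}$, and with $B_s$ elsewhere. Then $E'\subset RB_*$ and $|RB_*\setminus E'|=O(R^{d-1})$. Fix $x_1\in\Omega\setminus\overline{B_*}$ and let $B'$ be the ball about $Rx_1$ of volume $|RB_*\setminus E'|$. Its radius is $o(R)$. So, for large $R$, the set $E=E'\cup B'$ has volume $R^dV$ and lies in $R\Omega$, and $\cP(B')=o(R^{d-1})$.

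Let $\chi_i,\tilde\chi_i,\gamma_i$ be the images of $\chi,\tilde\chi,\gamma$ under $S_i$. Put $\chi_0=\prod_i\tilde\chi_i$, so that $\sum_{i=0}^n\chi_i^2=1$. We claim that
\begin{equation}\label{eq-glue}
\int\big(\chi_0^2p_E+|\nabla\chi_0|^2\big)\le n\int_{Q_r}\big(\tilde\chi^2p_G+|\nabla\tilde\chi|^2\big)+o(R^{d-1}).
\end{equation}
The open unit neighborhood of $S_iQ_r$ meets no $S_lQ_{r-2}$ with $l\ne i$. In this neighborhood $E$ and $S_iG$ differ only within $S_i\HH\setminus B_s$, hence on a set of measure $O(1/R)$. So $p_E=p_{S_iG}+O(1/R)$ on $S_iQ_r$. Outside the cubes $S_iQ_r$ we have $\nabla\chi_0=0$ and $p_E\le p_{B_s}+p_{B'}$. With $c_1=\int_\R p_\HH\dd x_d$,
\begin{equation*}
\cP(B_s)=\big(c_1\Per(B_*)+o(1)\big)R^{d-1},\qquad\int_{S_iQ_r}p_{B_s}=c_1r^{d-1}+O(1/R).
\end{equation*}
By \eqref{eq-pack}, the integral of $p_{B_s}$ outside the cubes is $o(R^{d-1})$. This proves \eqref{eq-glue}.

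Finally, let $\phi=\chi_0\psi_E$ and
\begin{equation*}
\Gamma=\sum_{i=1}^n\chi_i\gamma_i\chi_i+\phi\Pi_k\phi .
\end{equation*}
Then $0\le\Gamma\le\sum_{i=0}^n\chi_i^2=1$. For large $R$ the functions $\chi_1,\dots,\chi_n,\phi$ have compact support in $R\Omega$, so $\Gamma$ is a state in $R\Omega$. The first sum has trace $O(R^{d-1})$, and $\rho_d\int\phi^2=N+O(R^{d-1})$. Hence $\tr\Gamma=N$ for some $k=1+O(1/R)$. By Lemma \ref{lem-trial} and \eqref{eq-glue},
\begin{equation*}
m_N\le\cE(E,\Gamma)\le nr^{d-1}\sigma'+o(R^{d-1}).
\end{equation*}
Using \eqref{eq-pack} and taking the infimum over cells gives the upper bound. Every cell has finite cost, so $\sigma<\infty$. By \eqref{eq-coercive} and Lemma \ref{lem-semi}, $m_N\ge cV^{1-1/d}R^{d-1}$ for large $N$, so $\sigma>0$.
\end{proof}

\section{Shape of optimal wells}\label{sec-shape}

For the matching lower bound, we cut cells out of a given well near the boundary of its limit. The facts we need about sets of finite perimeter can be found in \cite{Ma}.

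\begin{lemma}[Lower bound]\label{lem-lower}
Along a sequence $N\to\infty$, let $E_N\subset\Omega$ have volume $V$, and let $\gamma_N$ be states of trace $N$ with $\cE(RE_N,\gamma_N)=O(R^{d-1})$. Then, along a subsequence, $E_N$ converges in $L^1$ to a set $F$ of finite perimeter, and
\begin{equation*}
\liminf R^{1-d}\cE(RE_N,\gamma_N)\ge\sigma\Per(F).
\end{equation*}
\end{lemma}

\begin{proof}
\emph{Step 1: compactness.} By \eqref{eq-coercive}, the measures $\pi_N=R\,p_{RE_N}(Rx)\dd x$ have bounded mass $R^{1-d}\cP(RE_N)$, and they are supported in a fixed compact set. We may assume that they converge weakly to a finite measure $\pi_\infty$. By \eqref{eq-psi}, the functions $\psi_{RE_N}(Rx)$ are bounded in $W^{1,1}$ and differ from $\one_{E_N}$ by $O(1/R)$ in $L^1$. So a subsequence of $E_N$ converges to a set $F$ of finite perimeter and volume $V$.

\emph{Step 2: choice of cubes.} Let $\tau=1/M$ with an integer $M\ge2$. For $x$ in the reduced boundary $\partial^*F$, let $\HH_x$ be the tangent half-space of $F$ at $x$. By De Giorgi's blowup theorem, every sufficiently small closed cube $Q$ with center $x$, side $\ell$ and a face parallel to $\partial\HH_x$ satisfies
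\begin{equation}\label{eq-blowup}
|(F\triangle\HH_x)\cap Q|<\tau^3\ell^d,\qquad|\Per(F;Q)-\ell^{d-1}|\le\tau\ell^{d-1}.
\end{equation}
Vitali's theorem \cite[Theorem 1.10]{Fa} provides a disjoint sequence of such cubes for which either $\sum\ell^{d-1}=\infty$ or $\mathcal H^{d-1}$-almost all of $\partial^*F$ is covered. The first alternative is excluded by \eqref{eq-blowup}. Hence there are finitely many disjoint such cubes $Q^1,\dots,Q^n$ with
\begin{equation}\label{eq-vitali}
(1-\tau)\Per(F)\le\sum_i\ell_i^{d-1}\le2\Per(F).
\end{equation}

\emph{Step 3: localization.} Consider one of the cubes, in coordinates where it is $\overline{Q_\ell}$ and $\HH_x=\HH$. Put $q=\tau^2\ell/3$. Each point lies in at most two of the $M$ compact frames
\begin{equation*}
\overline{Q_{s+3q}}\setminus Q_s,\qquad s=(1-\tau)\ell+3kq,\quad k=0,\dots,M-1 .
\end{equation*}
We fix $s$ so that the corresponding frame $\Phi_i$ satisfies
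\begin{equation}\label{eq-frame}
\limsup\pi_N(\Phi_i)\le\pi_\infty(\Phi_i)\le2\tau\pi_\infty(Q^i).
\end{equation}
Take cutoffs $\chi_i,\tilde\chi_i$ with $\chi_i^2+\tilde\chi_i^2=1$ and gradients $O(1/R)$, such that $\chi_i=1$ on $Q_{Rs}$ and $\chi_i=0$ outside $Q_{R(s+q)}$. Here and below the $O$-terms may depend on $\tau$, $V$ and the cubes. With $\chi_0=\prod_i\tilde\chi_i$ we have $\sum_{i=0}^n\chi_i^2=1$, and hence
\begin{equation*}
\sum_{i=0}^n|\nabla(\chi_if)|^2=|\nabla f|^2+|f|^2\sum_{i=0}^n|\nabla\chi_i|^2\qquad\text{for }f\in H^1(\R^d).
\end{equation*}
Since $\tr\gamma_N=O(R^d)$, this gives
\begin{equation}\label{eq-ims}
\cE(RE_N,\gamma_N)=\sum_{i=0}^n\cE(RE_N,\gamma_N;\chi_i)+O(R^{d-2}).
\end{equation}
By \eqref{eq-local},
\begin{equation}\label{eq-rest}
\cE(RE_N,\gamma_N;\chi_0)\ge-CR^{d-1}\sum_{i=1}^n\pi_N(\Phi_i)-O(R^{d-2}).
\end{equation}

\emph{Step 4: each cube gives a cell.} Return to the coordinates of $Q^i$ and write $E=RE_N$. For $t\in[s+q,s+2q]$, let $G$ agree with $E$ in $Q_{Rt}$ and with $\HH$ elsewhere. Distinguishing which of the points $x$ and $x+h$ lie in $Q_{Rt}$, we see that
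\begin{equation}\label{eq-pG}
p_G\le p_E+p_\HH+\omega_d\one_{D_t},\qquad D_t=(E\triangle\HH)\cap\big\{\big|2|x|_\infty-Rt\big|\le2\big\}.
\end{equation}
For large $N$ we have $D_t\subset Q_{R\ell}$, and $|(E\triangle\HH)\cap Q_{R\ell}|\le\tau^3(R\ell)^d$ by \eqref{eq-blowup}. A given point lies in $D_t$ only for $t$ in an interval of length $4/R$. So we can choose $t$ with
\begin{equation*}
|D_t|\le\frac4{Rq}\tau^3(R\ell)^d=12\tau(R\ell)^{d-1}.
\end{equation*}
Put $r=Rt+2$. Then $(r,G,\gamma_N,\chi_i,\tilde\chi_i)$ is a cell, $r\ge(1-\tau)R\ell$, and $\cE(G,\gamma_N;\chi_i)=\cE(E,\gamma_N;\chi_i)$. For large $N$, the part of $Q_r$ where $\tilde\chi_i\ne0$ lies in $R\Phi_i$. Moreover $\int_{R\Phi_i}p_\HH\le C\tau(R\ell)^{d-1}$ and $\int|\nabla\tilde\chi_i|^2=O(R^{d-2})$. The definition of $\sigma$ and \eqref{eq-pG} therefore give
\begin{equation}\label{eq-cube}
R^{1-d}\cE(RE_N,\gamma_N;\chi_i)\ge\sigma(1-\tau)^{d-1}\ell_i^{d-1}-C\pi_N(\Phi_i)-C\tau\ell_i^{d-1}-O(1/R).
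\end{equation}

Insert \eqref{eq-rest} and \eqref{eq-cube} into \eqref{eq-ims}. By \eqref{eq-vitali} and \eqref{eq-frame},
\begin{equation*}
\liminf R^{1-d}\cE(RE_N,\gamma_N)\ge\sigma(1-\tau)^d\Per(F)-C\tau\big(\pi_\infty(\R^d)+\Per(F)\big).
\end{equation*}
It remains to let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ball}]
Part (i) is Lemma \ref{lem-exist}. Let $E_N$ be optimal wells, and let $\gamma_N$ be the projection on the first $N$ eigenfunctions after dilation, so that $\cE(RE_N,\gamma_N)=m_N$. By Lemmas \ref{lem-upper} and \ref{lem-lower}, every subsequence has a further subsequence along which $E_N\to F$ with $|F|=V$ and
\begin{equation*}
\sigma\Per(F)\le\liminf R^{1-d}m_N\le\limsup R^{1-d}m_N\le\sigma\Per(B_*).
\end{equation*}
Since $\sigma>0$, the isoperimetric theorem shows that $F$ is a translate of $B_*$ up to a null set, and that equality holds throughout. This proves (iii). Together with \eqref{eq-scale}, it also proves (ii).
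\end{proof}

\section{Segregation on the lattice}\label{sec-lattice}

In this section $U>0$ is arbitrary, and $c,C$ depend only on $d$. With $\mu$ as in \eqref{eq-bulk}, let $T_+=(\varepsilon-\mu)_+$ and $T_-=(\mu-\varepsilon)_+$. We define $b$ by \eqref{eq-b}, integrating over $[-\pi,\pi]^d$. Since $\varepsilon(\xi)$ is comparable to $|\xi|^2$ on this cube, $\mu$ is comparable to $\nu^{2/d}$.

\begin{lemma}\label{lem-lattice}
If $\mu\le1$ and $\eta\in[-\pi,\pi]^d$, then
\begin{align*}
b(\eta)&\ge c\,\mu^{d/2}\min\{|\eta|^2,\mu\},\\
\int\big(T_-(\xi+\eta)-T_-(\xi)\big)^2\dd\xi&\le C\mu^{1+d/2}\min\{|\eta|^2,\mu\}.
\end{align*}
\end{lemma}

\begin{proof}
The function $T_-$ is bounded by $\mu$, and its support has measure at most $C\mu^{d/2}$. Its Lipschitz constant is at most $2\sqrt\mu$, because $|\nabla\varepsilon|^2\le4\varepsilon$. This proves the second inequality.

For the first, put $y_i=2\sin(\xi_i/2)$, so that $\varepsilon=|y|^2$ and $\dd\xi\ge\dd y$. Consider the points with $\mu/2\le|y|^2<\mu$ in the cone where $y_i\eta_i\ge0$ and $|y_i|\ge|y|/(2\sqrt d)$ for all $i$. At these points $|\xi_i|<\pi/3$ and $|\sin\xi_i|\ge c\sqrt\mu$. Thus, for some $c_2=c_2(d)>0$,
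\begin{equation*}
\delta:=\varepsilon(\xi+\eta)-\varepsilon(\xi)=2\sum_i\big(\cos\xi_i\,(1-\cos\eta_i)+\sin\xi_i\sin\eta_i\big)\ge c_2\sqrt\mu\,|\eta| .
\end{equation*}
Let $\delta_0=\min\{c_2\sqrt\mu\,|\eta|,\mu\}$. The part of the cone where $u=T_-(\xi)$ lies between $\delta_0/4$ and $\delta_0/2$ has measure at least $c\mu^{d/2-1}\delta_0$. There the integrand $u(1-u/\delta)_+$ is at least $\delta_0/8$. Hence $b(\eta)\ge c\mu^{d/2-1}\delta_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lattice}]
Let $h=-\Delta+U\one_{\Z^d\setminus E}$. Then $\Sigma_N(U,E)$ is the infimum of $\tr(h\gamma)$ over $0\le\gamma\le1$ with $\tr\gamma=N$. Since $(2\pi)^{-d}\int T_-\dd\xi=\mu\nu-e(\nu)$,
\begin{equation*}
\tr(h\gamma)-e(\nu)|E|=\tr\big((h-\mu)\gamma\big)+\tr(\one_ET_-\one_E).
\end{equation*}
If the constant in the hypothesis is small, then $\mu\le\min\{1,U/2\}$, so $U-T_-\ge U/2$. The proof of Lemma \ref{lem-key} with $\chi=1$ then applies on $\Z^d$ without change. With Lemma \ref{lem-lattice} it gives
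\begin{align*}
\tr(h\gamma)-e(\nu)|E|&\ge\int|\hat\one_E|^2b\dd\eta-\frac2U\|T_-\one_E-\one_ET_-\|_2^2\\
&\ge\Big(c-\frac{C\mu}U\Big)\mu^{d/2}\int|\hat\one_E|^2\min\{|\eta|^2,\mu\}\dd\eta .
\end{align*}
After decreasing the constant in the hypothesis once more, the first factor is at least $c/2$. We also have $\min\{|\eta|^2,\mu\}\ge\mu\,\varepsilon(\eta)/(4d)$ and $\int|\hat\one_E|^2\varepsilon\dd\eta=|\partial E|$. This proves the lower bound.

For the upper bound, which is of the type given in \cite{FLU}, let $\Pi$ be the multiplier with symbol $\one_{\{\varepsilon<\mu\}}$ and take $\gamma=\one_E\Pi\one_E$. The kernel of $\Pi$ equals $\nu$ on the diagonal. On pairs of neighbors it has a constant value $\nu'\le\nu$, and $e(\nu)=2d(\nu-\nu')$. So $\tr\gamma=N$ and $\tr(h\gamma)=e(\nu)|E|+\nu'|\partial E|$.

The last assertion follows by comparing a minimizer with a nearly cubical set of the same cardinality.
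\end{proof}

\end{document}
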